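# Lattice polytopes with the most lattice points: the conjectures of Hensley and Nill

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hensley's 1983 conjecture that the Zaks–Perles–Wills simplex has the most lattice points among lattice simplices with one interior lattice point. In all sufficiently large dimensions we prove that it is the unique maximizer among all lattice polytopes with any given positive number of interior lattice points. This settles Nill's conjecture in those dimensions. The proof also gives the sharp volume bound there.

## 1. Introduction

For an $n$-dimensional polytope $Q$, let $G(Q)$ be its number of lattice points and put $\operatorname{Vol}Q=n!\operatorname{vol}Q$. Let $\mathcal P^d(k)$ be the set of $d$-dimensional lattice polytopes with exactly $k\ge1$ interior lattice points. We write $\kappa=k+1$, and $\cong$ for unimodular equivalence.

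Define Sylvester's sequence by $t_1=1$, $s_j=t_j+1$ and $t_{j+1}=t_js_j$. The simplex
$$S_{d,k}=\operatorname{conv}(0,s_1e_1,\dots,s_{d-1}e_{d-1},\kappa t_de_d)$$
of Zaks, Perles and Wills [ZPW] belongs to $\mathcal P^d(k)$ and has $\operatorname{Vol}S_{d,k}=\kappa t_d^2$.

Hensley [H] proved that $G$ is bounded on $\mathcal P^d(k)$. He conjectured that $S_{d,1}$ maximizes $G$ among the simplices in $\mathcal P^d(1)$. Nill [N, Conjecture 1.7] conjectured that for $d\ge4$ it is the unique maximizer in all of $\mathcal P^d(1)$. For general $k$, the inequality $G(P)\le G(S_{d,k})$ is the first case of [CCJP, Conjecture 1.2].

### Previous results

Scott [S] found the maximum of $G$ for $d=2$. Classifications give it for $d=3$ and $k\le2$ [K, BK], for tetrahedra with $k\le 11$ [B], and for reflexive 4-polytopes (see [N]). In general dimension, the known bounds combine Blichfeldt's inequality $G(P)\le d+\operatorname{Vol}P$ with one of the following volume bounds.

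- For simplices with $k=1$, $\operatorname{Vol}P\le2t_d^2$ (Averkov, Krümpelmann and Nill [AKN1]). They note that Hensley's conjecture on $G$ remains open.
- The same bound holds for reflexive polytopes with $d\ge4$ (Balletti, Kasprzyk and Nill [BKN]).
- For simplices with any $k$, $\operatorname{Vol}P\le(d+1)kt_d^2$. For arbitrary polytopes, $\operatorname{vol}P\le k\,(d(2d+1)t_{2d+1})^d$. Both bounds are from [AKN2].

The sharp bound $\operatorname{Vol}P\le\kappa t_d^2$ is also known for simplices having a facet with exactly one relative interior lattice point (Averkov [A2]), and for $d=3$ (Liu, Tang, Tao and Zhang [LTTZ]).

### New results

**Theorem 1 (Hensley's conjecture).** Let $d\ge3$ and let $S\in\mathcal P^d(1)$ be a simplex. Then $G(S)\le G(S_{d,1})$. For $d\ge4$, equality holds only if $S\cong S_{d,1}$.

**Theorem 2.** There is an absolute constant $d_0$ such that for all $d\ge d_0$, all $k\ge1$ and all $P\in\mathcal P^d(k)$ with $P\not\cong S_{d,k}$,
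$$G(P)<G(S_{d,k})\qquad\text{and}\qquad\operatorname{Vol}P<\operatorname{Vol}S_{d,k}.$$

**Theorem 3.** For all $d,k\ge1$ and $P\in\mathcal P^d(k)$, we have $\operatorname{vol}P\le k\,(d2^d)^d\,t_d^2$.

Theorem 3 lowers the general bound on volume, and hence on $G$, from $k\,2^{O(d4^d)}$ to the optimal order $k\,t_d^{2+o(1)}$. The constant $d_0$ is effective, but we have not computed it. For $d<d_0$ we obtain the exact maximum only in the setting of Theorem 1.

### Method

We start from the key idea of [A2], which adapts an argument of Pikhurko [P]. One compares a simplex with the box whose side lengths are the barycentric coordinates of a lattice point. Over a base with a single interior lattice point, the last direction then costs only a factor $k+1$.

We use this box as a tile. Rounding down to the box grid is injective on lattice points, and the resulting count is controlled by a convex function. To treat general polytopes, we show that an extremal polytope projects onto a base with one interior lattice point and lies in a region where the rounding still works.

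### Conventions

We use the elementary facts
$$\sum_{i\le j}\frac1{s_i}=1-\frac1{t_{j+1}},\qquad t_j\cdot t_jt_{j+1}\cdots t_{m-1}\le t_m\ \ (j<m),\qquad \log t_j\asymp2^j\ \ (j\ge2).\tag{1}$$
The $s_i$ are pairwise coprime. Put
$$T_j=\operatorname{conv}(0,s_1e_1,\dots,s_je_j),\qquad h_j(y)=t_{j+1}\Big(1-\sum_{i\le j}y_i/s_i\Big).$$
The facets of $T_j$ are cut out by the integral affine functions $y_1,\dots,y_j,h_j$. All of them equal $1$ at the unique interior lattice point $\mathbf 1=(1,\dots,1)$.

We also use Brunn's theorem: the $n$-th root of the volume of the $n$-dimensional fibres of a projected convex body is concave.

## 2. Three tools

Let $\beta_1\ge\dots\ge\beta_m>0$, and suppose that $\varepsilon_j=1-\beta_1-\dots-\beta_j$ is positive for $0\le j\le m$. The *product–sum inequalities* are
$$\beta_1\cdots\beta_j\le\varepsilon_j\qquad(1\le j\le m).\tag{PS}$$
Call $j$ *steep* if $\varepsilon_j\le\beta_j$, or equivalently $\varepsilon_j\le\varepsilon_{j-1}/2$. Put
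$$Y_j=\log(\beta_1\cdots\beta_j\,\varepsilon_j\,t_{j+1}^2),\qquad\varphi(u)=\log u-1+1/u.$$
We have $\varphi\ge0$, with equality only at $u=1$.

Part (a) of the next lemma goes back to Izhboldin and Kurliandchik; see [N, AKN1]. Parts (b) and (c) provide stability.

**Lemma 4.**

(a) If (PS) holds, then $\varepsilon_j\ge1/t_{j+1}$ for all $j$.

(b) If $\varepsilon_i\ge1/t_{i+1}$ for all $i$ and $j$ is steep, then $Y_j\ge\varphi(\varepsilon_jt_{j+1})+\sum_{i\le j}\varphi(\beta_is_i)$.

(c) If (PS) holds and $j\ge2$ is steep, then $Y_{j-1}\le\frac23Y_j$.

*Proof.* Put $\Delta_i=\varepsilon_i-1/t_{i+1}$. Then $\Delta_0=0$ and $\beta_i-1/s_i=\Delta_{i-1}-\Delta_i$. Summation by parts gives
$$\log(\beta_1\cdots\beta_jt_{j+1})=\sum_{i\le j}\varphi(\beta_is_i)+\sum_{i<j}\Delta_i\Big(\frac1{\beta_{i+1}}-\frac1{\beta_i}\Big)-\frac{\Delta_j}{\beta_j}.$$
If $j$ is the first index with $\Delta_j<0$, the right side is positive, while (PS) makes the left side negative. This proves (a). Adding the identity $\log(\varepsilon_jt_{j+1})=\varphi(\varepsilon_jt_{j+1})+\Delta_j/\varepsilon_j$ proves (b).

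For (c) we may assume $Y_{j-1}\ge0$, since $Y_j\ge0$. Put $p=\beta_1\cdots\beta_{j-1}$, $\varepsilon=\varepsilon_{j-1}$ and $X=(p\varepsilon)^{-1/2}$. Then $1/\varepsilon\le X\le t_j$ and $\varepsilon/2\le\beta_j\le\varepsilon/(1+p)$. Hence
$$\big(p\beta_j(\varepsilon-\beta_j)\big)^{-1/2}\le\frac{1+p}{p\varepsilon}\le X(X+1).$$
Since $(t_j+1)/(X+1)\ge(t_j/X)^{1/2}$, we get $Y_j\ge3\log(t_j/X)=\frac32Y_{j-1}$. ∎

The next argument is that of [A1], refining [H, LZ]. For us it is essential that $q$ need not be a lattice point.

**Lemma 5.** Let $x=\sum_{i\le j}\beta_iv_i+\varepsilon q$ be a convex combination with positive coefficients, where $x$ and the $v_i$ are lattice points. If $\beta_1\cdots\beta_j>\varepsilon$, then some convex combination $\sum\beta_i'v_i+\varepsilon'q$ with all $\beta'_i>0$ and $\varepsilon'\ge2\varepsilon$ is a lattice point.

*Proof.* The linear forms $z_i-\beta_i(z_1+\dots+z_j)$ have determinant $\varepsilon$. By Minkowski's theorem there is a nonzero $z\in\mathbb Z^j$ with $|z_i-M\beta_i|<\beta_i$ for all $i$, where $M=\sum z_i$. We may assume $M\ge0$. Since $M=0$ would force $z=0$, we have $M\ge1$. Take the point $(M+1)x-\sum z_iv_i$. ∎

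For $\alpha\in\mathbb R_{>0}^{d-1}$ with $\varepsilon=1-\sum\alpha_i>0$, define
$$\Psi_\kappa(\alpha)=\sum_{m\in\mathbb Z_{\ge0}^{d-1}}\Big(1+\frac\kappa\varepsilon\big(1-\langle\alpha,m\rangle\big)\Big)_+ ,$$
where $u_+=\max(u,0)$. Summing over $m_d$ first shows that
$$\#\Big\{m\in\mathbb Z_{\ge0}^d:\ \sum_{i<d}\alpha_im_i+\frac\varepsilon\kappa m_d\le1\Big\}\le\Psi_\kappa(\alpha).\tag{2}$$
Equality holds if $\kappa/\varepsilon$ and all $\kappa\alpha_i/\varepsilon$ are integers. In particular, $\Psi_\kappa(\sigma)=G(S_{d,k})$ for $\sigma=(1/s_1,\dots,1/s_{d-1})$.

**Lemma 6.**

(a) Suppose that $\alpha$ is nonincreasing, its partial sums are at most those of $\alpha'$, and the total sums agree. Then $\Psi_\kappa(\alpha)\le\Psi_\kappa(\alpha')$.

(b) If $\Psi_\kappa\le N$ at both ends of a segment, then $\Psi_\kappa\le N$ on the segment. If the inequality is strict at one end, it is strict everywhere except possibly at the other end.

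*Proof.* The function $\varepsilon\Psi_\kappa$ is a locally finite sum of positive parts of affine functions. Thus $\varepsilon(\Psi_\kappa-N)$ is convex, which gives (b). It is also symmetric in the coordinates. In (a), the Hardy–Littlewood–Pólya theorem makes $\alpha$ a convex combination of permutations of $\alpha'$. ∎

## 3. Proof of Theorem 1

Let $x$ be the interior lattice point of $S$, with barycentric coordinates $\beta_1\ge\dots\ge\beta_{d+1}$. By Lemma 5, (PS) holds with $m=d$. Put $\alpha=(\beta_1,\dots,\beta_{d-1})$ and $u=(\beta_d+\beta_{d+1})/2$.

**Rounding.** Map a lattice point $p\in S$ with barycentric coordinates $p_i$ to $(\lfloor p_i/\beta_i\rfloor)_{i\le d}$. Suppose that $p,p'$ have the same image and $p_{d+1}\ge p'_{d+1}$. Then all barycentric coordinates of $x+p-p'$ are positive, so $p=p'$. The map is therefore injective.

Each image $m$ satisfies $\sum_{i\le d}\beta_im_i\le1$, and $\beta_d\ge u$. Hence (2) gives $G(S)\le\Psi_2(\alpha)$.

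**Reduction to $d$ candidates.** For $1\le j\le d$ put $u_j=1/((d+2-j)t_j)$ and
$$\gamma^j=(1/s_1,\dots,1/s_{j-1},u_j,\dots,u_j)\in\mathbb R^{d+1}.$$
These vectors also occur in [AKN1]. Let $\alpha^j$ consist of the first $d-1$ coordinates of $\gamma^j$, and put $N_j=\Psi_2(\alpha^j)$. Then $\alpha^d=\sigma$ and $N_d=G(S_{d,1})$.

By Lemma 4(a) we have $u_d\le u\le u_1$. So for some $j<d$, the segment $[\gamma^j,\gamma^{j+1}]$ contains a point of the form
$$(1/s_1,\dots,1/s_{j-1},*,u,\dots,u).$$
Its partial sums dominate those of $(\alpha,u,u)$. For the first $j-1$ sums this is Lemma 4(a). For the others it holds because every coordinate of $(\alpha,u,u)$ is at least $u$. Lemma 6 gives $\Psi_2(\alpha)\le\max(N_j,N_{j+1})$. Moreover, if $N_i<N_d$ for all $i<d$, then $\Psi_2(\alpha)=N_d$ forces $u=u_d$.

**Comparing the candidates.** Put $n=d+2-j$ and $c_n(h)=\binom{nh+n-1}{n-1}$. By the equality case of (2),
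$$N_j=\sum_{p\in T_{j-1}\cap\mathbb Z^{j-1}}c_n(h_{j-1}(p)).$$
For $d=3$ this gives $N_1,N_2,N_3=35,39,39$, which proves the theorem in that case. Let $d\ge4$. We show that $N_j<N_{j+1}$ for $j<d$.

For $j=1$,
$$N_1=\binom{2d+1}{d}\le\frac94\binom{2d}{d-1}<\Big(\frac{11}8\Big)^{d-1}\binom{2d}{d-1}\le\binom{3d-1}{d-1}\le N_2.$$

Let $j\ge2$. Above a lattice point with $h_{j-1}=h$, the simplex $T_j$ has lattice points with $h_j=h+lt_j$ for $l=0,\dots,h$. It therefore suffices to prove
$$c_n(h)<\sum_{l=0}^hc_{n-1}(h+lt_j)\qquad(h\ge1),\tag{3}$$
since both sides equal $1$ for $h=0$.

The polynomial $\psi(a)=\binom{a+n-2}{n-2}$ is convex for $a\ge0$. The left side of (3) is less than $\frac n{n-1}(h+1)\psi(nh)$. By Jensen's inequality, the right side is at least $(h+1)\psi(A)$, where $A=(n-1)h(1+t_j/2)$. Also
$$\frac{\psi(A)}{\psi(nh)}\ge\frac{A+1}{nh+1}.$$
For $n\ge4$ this ratio is at least $7/5>n/(n-1)$. For $n=3$ we have $t_j\ge6$, and the ratio is at least $9/4>3/2$. This proves (3), and with it the inequality of Theorem 1.

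**Equality.** Let $d\ge4$ and $G(S)=N_d$. Then $u=u_d$, so $\varepsilon_{d-1}=1/t_d$. The index $d-1$ is steep by Lemma 4(a), and (PS) gives $Y_{d-1}\le0$. Lemma 4(b) now yields $\alpha=\sigma$.

The rounding map is thus a bijection onto $S_{d,1}\cap\mathbb Z^d$. Since $2t_de_d$ is an image, $\beta_d=1/(2t_d)$. In the coordinates $y_i=p_i/\beta_i$ we have $S=S_{d,1}$, and the original lattice becomes a lattice $\Gamma$ containing $0$ and $\mathbf 1$.

An integer point on the facet opposite $0$ can only be the image of itself. Hence $\Gamma$ contains $\mathbf 1+e_d$ and $e_i+2t_d(1-1/s_i)e_d$ for $i<d$. It follows that $\Gamma\supseteq\mathbb Z^d$. Every point of $\Gamma\cap[0,1)^d$ lies in $S$ and rounds to $0$, so injectivity gives $\Gamma=\mathbb Z^d$. ∎

## 4. Deep lattice points and Theorem 3

Let $Q$ be an $n$-dimensional lattice polytope with an interior lattice point $x$. We use two measures of depth.

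- $H(Q,x)$ is the supremum of $\max_Qf/f(x)$ over nonzero affine functions $f\ge0$ on $Q$. The same bound then holds for nonnegative concave $f$, by taking an affine majorant touching at $x$.
- $D(Q)$ is the least $D\ge1$ such that, for every $c\in Q$, the set $\frac1Dc+(1-\frac1D)Q$ contains an interior lattice point of $Q$.

A primitive integral affine function defining a facet is at least $1$ at $x$ and at most $\operatorname{Vol}Q$ on $Q$. Therefore
$$D(Q)\le H(Q,x)\le\operatorname{Vol}Q.\tag{4}$$

**Lemma 7.** Let $c\in\operatorname{int}Q$. Let $\delta\in(0,1]$ be maximal such that $\delta c+(1-\delta)Q$ contains a lattice point $x$. If $\delta<1$, then
$$x=\delta c+\sum_{i\le m}\beta_iv_i,$$
where $m\le n$, the $v_i$ are affinely independent vertices of a facet, and $\beta_1\ge\dots\ge\beta_m>0$ satisfy (PS). Consequently $\delta\ge1/t_{m+1}$, and $D(Q)\le t_{n+1}$.

*Proof.* By maximality, $(x-\delta c)/(1-\delta)$ lies on a facet. Carathéodory's theorem gives the representation. If (PS) failed at $j$, we could collect $c,v_{j+1},\dots,v_m$ into the point $q$ of Lemma 5. We would obtain a lattice point in which $c$ has coefficient at least $2\delta$, a contradiction.

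Lemma 4(a) gives $\delta=\varepsilon_m\ge1/t_{m+1}$. The bound on $D(Q)$ extends to boundary points $c$ by a limit, since $Q$ has finitely many interior lattice points. ∎

**Lemma 8.** Let $Q'$ be the projection of $Q$ along a lattice vector. Let $x$ be an interior lattice point of $Q$ with image $x'$. Suppose that the fibre through $x$ has lattice length $w$, and that $x$ has distance $b$ from its nearer end. Then
$$b\ge1/\operatorname{Vol}Q',\qquad H(Q,x)\le(w/b)\,H(Q',x').$$

*Proof.* That end lies on a facet which is not parallel to the fibre. A lattice simplex spanning this facet projects to a full-dimensional lattice simplex in $Q'$, of normalized volume $v\le\operatorname{Vol}Q'$. By Cramer's rule, $b\in\frac1v\mathbb Z$.

If $f\ge0$ is affine on $Q$, its fibrewise maximum is concave on $Q'$ and is at most $(w/b)f(x)$ at $x'$. This gives the second inequality. ∎

**A flag of projections.** We use a construction in the style of Korkine–Zolotarev reduction. Given $P\in\mathcal P^d(k)$, put $P_d=P$. Let $L_j$ be the largest lattice length of a segment in $P_j$ parallel to a lattice vector. Let $P_{j-1}$ be the projection of $P_j$ along such a segment, with the quotient lattice. Lift that segment to a segment $I_j\subseteq P$.

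Choose lattice coordinates in which $P\to P_j$ keeps the first $j$ coordinates. Then $I_j$ has direction vector $L_je_j$ plus a combination of $e_{j+1},\dots,e_d$. Put $D_j=D(P_j)\le t_{j+1}$, with $D_0=1$. We have
$$\operatorname{vol}P_j\le L_j\operatorname{vol}P_{j-1},\qquad L_{j-1}\le2L_j.\tag{5}$$
For the second inequality, use the norm with unit ball $P_j-P_j$. Its shortest nonzero lattice vector $e_j$ has norm $1/L_j$. A shortest vector of the quotient has a lattice lift of norm at most $1/L_{j-1}+1/(2L_j)$, and this must be at least $1/L_j$.

**Lemma 9.** For $0\le j<d$, we have $\prod_{i>j}\big(\lceil L_i/(dD_j)\rceil-1\big)\le k$.

*Proof.* The parallelepiped $Z=\frac1{d-j}\sum_{i>j}I_i\subseteq P$ lies over a single point of $P_j$. By the definition of $D_j$, some translate of $Z/D_j$ lies in $P$ over an interior lattice point of $P_j$. Its relative interior is contained in $\operatorname{int}P$. Its edge matrix is triangular, with diagonal entries at least $L_i/(dD_j)$. Choosing integer coordinates successively gives the stated number of lattice points in that relative interior. ∎

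*Proof of Theorem 3.* Call $j<d$ *thick* if $L_i>dD_j$ for all $i>j$. For thick $j$, Lemma 9 gives $\prod_{i>j}L_i\le k(2dD_j)^{d-j}$. If $j$ is not thick, (5) gives $L_{j+1}\le d2^dD_j$.

Let $j$ be the least thick index, or $j=d$ if there is none. Then
$$\operatorname{vol}P\le\prod_iL_i\le k(d2^d)^d\;t_1\cdots t_j\,t_{j+1}^{d-j}.\tag{6}$$
By (1), the product of the $t$'s is at most $t_d^2$ if $j\ge d-1$. If $j\le d-2$, it is at most $t_{j+1}^{d-j+1}\le t_d^{3/2}$. ∎

## 5. Proof of Theorem 2

Suppose that $P\in\mathcal P^d(k)$ satisfies
$$G(P)\ge G(S_{d,k})\qquad\text{or}\qquad\operatorname{Vol}P\ge\kappa t_d^2.\tag{7}$$
We show that $P\cong S_{d,k}$ when $d$ is large. All $O$- and $o$-terms refer to $d\to\infty$ and are uniform in $k$, $P$ and the indices. Put
$$r=\lfloor\tfrac12\log_2d\rfloor,\qquad\theta=1+d^{-3}.$$
For $j\ge r$ we have $d^{O(j^2)}=t_j^{o(1)}$. Also $t_{r+4}=2^{O(\sqrt d)}$ and $\theta^{O(d^2)}=1+o(1)$.

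A simplex $\operatorname{conv}(0,c_1e_1,\dots,c_ne_n)$ has at least as many lattice points as its volume, by rounding down. With Blichfeldt's inequality, either alternative in (7) therefore gives
$$\operatorname{vol}P\ge2^{-O(d^2)}\kappa t_d^2.\tag{8}$$

### Step 1. The sizes of the projections

We claim that for $r\le j<d$,
$$L_j\le d^4t_j,\qquad\operatorname{Vol}P_j\le d^{5j}t_{j+1},\qquad D_j=t_{j+1}^{1-o(1)},\qquad L_{j+1}\ge d^3.\tag{9}$$

By (6) and (8), no index $j\le d-2$ is thick. Thus $L_i\le d2^dD_{i-1}$ for $i<d$, and Lemma 9 gives $L_d\le d\kappa D_{d-1}$. Put $E_j=\sum_{i=0}^j\log(t_{i+1}/D_i)$, a sum of nonnegative terms. Comparing $\prod L_i$ with (8), we find
$$E_{d-1}=O(d^2),\qquad L_i\ge2^{-O(d^2)}t_i\quad(1\le i\le d).$$

Let $1\le j<d$. Since $j-1$ is not thick, $L_l\le dD_{j-1}$ for some $l\ge j$. If $l>j$, then $2^{-O(d^2)}t_l\le dt_l^{1/2}$, so $2^l=O(d^2)$. Whether $l>j$ or $l=j$, (5) gives $L_j\le d^4D_{j-1}$. Hence
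$$D_j\le\operatorname{Vol}P_j\le d^{5j}e^{-E_{j-1}}t_{j+1}.$$
It follows that $E_{j-1}\le\frac12(E_j+5j\log d)$. Iterating downwards gives
$$E_j=O(d^22^{j-d}+j\log d)=o(2^j)\qquad(j\ge r).$$
This proves the first three claims in (9).

Finally, $D_i\le iL_i\operatorname{Vol}P_{i-1}$ gives $L_i\ge t_i^{1-o(1)}$ for $r<i<d$, and $L_d\ge L_{d-1}/2$. This proves the fourth.

### Step 2. We have $P_r\cong T_r$

Put $n=d-1$ and $J=r+2$. Choose $c\in\operatorname{int}P_n$ for which the number $\delta$ of Lemma 7 satisfies
$$\delta\le2/D_n\le2^{O(d^2)}/t_{n+1}.$$
Since $\delta\ge1/t_{m+1}$, we must have $m=n$. Taking the lattice point of Lemma 7 as origin, we obtain
$$0=\delta c+\sum_{i\le n}\beta_iv_i,\tag{10}$$
with linearly independent $v_i$.

*The coefficients.* The index $n$ is steep, because $\delta\le1/(2t_n)\le\varepsilon_{n-1}/2$. By (PS), $Y_n\le2\log(\delta t_{n+1})=O(d^2)$.

Suppose that $j>J$ and that $j,\dots,n$ are steep. Lemma 4(c) gives $Y_j\le(2/3)^{n-j}Y_n=o(2^j)$. By Lemma 4(b),
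$$\varepsilon_{j-1}\le2\beta_j\le2e^{Y_j+1}/s_j\le1/(2t_{j-1})\le\varepsilon_{j-2}/2.$$
So $j-1$ is steep too. Thus every $j\ge J$ is steep, and $Y_{J+1}\le2^{-d/2}$. Lemma 4(b), together with $\beta_l\ge\varepsilon_{l-1}/2\ge1/(2t_l)$ for $l>J$, now gives
$$\beta_is_i=1+O(2^{-d/4})\ \ (i\le J+1),\qquad\varepsilon_{J+1}\le\frac2{t_{J+2}},\qquad\frac{\varepsilon_l}{\beta_l}\le t_l^{-1+o(1)}\ \ (l>J).\tag{11}$$

*An exact relation.* Denote images in $P_J$ by bars, and use the norm with unit ball $P_J-P_J$. Points of $P_J$ have norm at most $1$. By (10) and (11), the lattice vector
$$\sum_{i\le J}\frac{t_{J+1}}{s_i}\bar v_i+\bar v_{J+1}$$
has norm $O(t_{J+1}2^{-d/4}+1/s_{J+1})$. By (9) this is less than $1/L_J$, so the vector is zero.

Writing $\bar v_0=\bar v_{J+1}$, we get
$$\sum_{i=1}^{J}\frac{t_{J+1}}{s_i}(\bar v_i-\bar v_0)=-t_{J+1}\bar v_0.$$
Reduction modulo $s_i$ shows that $\bar v_i=\bar v_0+s_if_i$ with lattice vectors $f_1,\dots,f_J$. Moreover $\bar v_0=-\sum f_i$.

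*The $f_i$ are independent.* Otherwise $\bar v_1,\dots,\bar v_{J+1}$ lie in a linear hyperplane spanned by $J-1$ of the vectors $\bar v_l$. The determinant with these vectors is a nonzero integral linear form $\chi$, and $|\chi|\le\operatorname{Vol}P_J$ on $P_J$. Let $l\ge J+2$ be the first index with $\chi(\bar v_l)\ne0$. Then (10) gives $\beta_l\le\varepsilon_l\operatorname{Vol}P_J$, contradicting (9) and (11).

*The $f_i$ form a lattice basis.* Let $T=\operatorname{conv}(\bar v_0,\dots,\bar v_J)$, with barycentric coordinates $\xi_0,\dots,\xi_J$. Put $R=\operatorname{Vol}P_J/t_{J+1}\le t_J^{o(1)}$. Comparing volumes shows that $|\xi_i|\le R$ on $P_J$, and that the lattice spanned by the $f_i$ has index $\iota\le R$.

Suppose that a lattice point $p$ is a convex combination of points of $P_J$ in which each vertex of $T$ has coefficient at least $\omega>0$. Then $p$ is interior. Every affine $f\ge0$ on $P_J$ satisfies $f(p)\ge\omega\sum_{i=0}^J f(\bar v_i)\ge\omega\max f/R$. So (4) and (9) give
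$$\omega\le R/D_J\le t_J^{-2+o(1)}.\tag{12}$$

If $\iota>1$, there is a lattice point $\bar v_0+\sum c_if_i$ with all $c_i\in(0,1]\cap\iota^{-1}\mathbb Z$, not all equal to $1$. Its barycentric coordinates are $c_i/s_i$ and $1/t_{J+1}+\sum(1-c_i)/s_i$. All are at least $1/(Rs_J)$, contradicting (12). Hence $\iota=1$, and we may identify $T$ with $T_J$.

*Conclusion.* Suppose that $q\in P_J$ has $\xi_i(q)=-\rho<0$. Take $p=\mathbf 1-e_i$ if $i\ge1$, and $p=\mathbf 1$ if $i=0$. Then $p\in T$ and $\xi_l(p)\ge1/s_J$ for $l\ne i$. With $\tau=1/(2Rs_J)$, write
$$p=\tau q+\sum_{l=0}^J\big(\xi_l(p)-\tau\xi_l(q)\big)\bar v_l.$$
Each vertex has coefficient at least $\tau\rho$. So (12) gives $\rho\le t_J^{-1+o(1)}<1/(3t_{r+1})$.

Since $L_r<s_{r+1}$, the vectors $f_{r+1}$ and $f_{r+2}$ vanish under $P_J\to P_r$. This projection therefore maps $T_J$ onto $T_r$. The barycentric coordinates with respect to $T_r$ are $\xi_1,\dots,\xi_r$ and $\xi_0+\xi_{r+1}+\xi_{r+2}$. They exceed $-1/t_{r+1}$ on $P_r$. At the vertices of $P_r$ they are multiples of $1/t_{r+1}$, hence nonnegative. Thus $P_r=T_r$.

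### Step 3. Fibres over interior lattice points are short

We claim the following for $r<j<d$.

**(F)** The fibre of $P_j$ over any interior lattice point of $P_{j-1}$ has length at most $\theta$. Each lattice point in it is within $\theta-1$ of an end.

We prove this by induction, together with the bound $H(P_j,p)\le d^{6j^2}t_{j+1}$ for all interior lattice points $p$. The latter holds for $j=r$, since $H(T_r,\mathbf 1)=t_{r+1}$.

Consider such a fibre, of length $w$. Let $p$ be a lattice point in its relative interior, at distance $b$ from the nearer end. By (4), (9) and Lemma 8,
$$b/w\le d^{6(j-1)^2}t_j/D_j\le t_j^{-1/2}.$$
So the open middle part of the fibre, of length $w(1-2t_j^{-1/2})$, contains no lattice point. Its length is therefore at most $1$, and (F) follows. Lemma 8 and (9) also give $w/b\le\theta d^{5(j-1)}t_j$, which yields the bound on $H(P_j,p)$.

### Step 4. The central fibre is large

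Move the origin to an interior lattice point of $P$. Let $y_1,\dots,y_r$ and $h=h_r$ be the facet functions of $P_r=T_r$. They equal $1$ at the new origin. Every affine $z\ge0$ on $P_r$ with $z(0)=1$ is a convex combination of them. Replace $P_j$ by $T_j$ for $j<r$, using the coordinate projections.

For $j<d$, write the fibre of $P_j$ over $0\in P_{j-1}$ as $[-a_j,b_j]e_j$, oriented so that $b_j\le a_j$. Put
$$\ell_j=\max(a_j,1)+b_j,\qquad\lambda_j=\ell_j/b_j,\qquad\Lambda_j=\lambda_1\cdots\lambda_j,\qquad V_j=\prod_{i\le j}\ell_i\Lambda_{i-1}.$$
For $j\le r$ we have $a_j=1$, $b_j=1/t_j$ and $V_j=\Lambda_j=t_{j+1}$. For $r<j<d$, (F) gives $\ell_j\le\theta$. Put $\ell_d=\kappa$. This bounds the length of the fibre of $P$ over any interior lattice point of $P_{d-1}$.

Let $A_j^i$ be the normalized $(i-j)$-dimensional volume of the fibre of $P_i$ over $0\in P_j$, with $A_i^i=1$. Then
$$A_{j-1}^i\le\ell_j\lambda_j^{i-j}A_j^i.\tag{13}$$
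For $i=j$ the factor $\lambda_j^{0}$ is read as $1$, and the claim is clear. For $n=i-j\ge1$, Brunn's theorem gives
$$A_{j-1}^i\le(n+1)A_j^i\int_{-a_j}^{b_j}(1-\omega s)^n\,ds$$
for some $\omega\in[-1/a_j,1/b_j]$. The integral is convex in $\omega$. Comparing the two endpoints shows that it is largest at $\omega=1/b_j$, which proves (13).

Define $W_i=t_{r+1}^{i-r+1}A_r^i$. Iterating (13), we get $\operatorname{Vol}P_i\le V_i$ for $i<d$, and
$$\operatorname{Vol}P_i\le W_i\le V_j\Lambda_j^{i-j}A_j^i\qquad(r\le j\le i,\ j<d).\tag{14}$$
We claim that
$$W_d\ge(1-o(1))\kappa t_d^2.\tag{15}$$
Under the second alternative in (7), this follows from (14). Assume the first.

Put $n=d-r$, and let $F_p$ be the fibre of $P$ over $p\in P_r$. By Brunn's theorem, $\operatorname{vol}F_p\le z(p)^n\operatorname{vol}F_0$ for an affine $z\ge0$ with $z(0)=1$.

Let $Z=\sum_{i>r}I_i/L_i$ and $\eta=\sum_{i>r}1/L_i\le d^{-2}$. Then $Z$ is a translate of a fundamental parallelepiped for the fibre lattice. Also $Z/\eta\subseteq F_c$ for some $c\in P_r$. So $(F_p+Z)/(1+\eta)$ lies in the fibre over $(p+\eta c)/(1+\eta)$. For a lattice point $p\in P_r$, this gives
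$$G(F_p)\le\operatorname{vol}(F_p+Z)\le\big(z(p)+\eta t_{r+1}\big)^n\operatorname{vol}F_0.$$

Use the $\ell^n$-norm on the set of lattice points of $P_r$, which has at most $2^n$ elements. We have $\|y_i\|\le2s_r\le t_{r+1}\le\|h\|$. Hence $\|z+\eta t_{r+1}\|\le(1+2\eta)\|h\|$, and
$$G(P)\le(1+o(1))\frac{W_d\,\|h\|^n}{n!\,t_{r+1}^{n+1}}.$$
The fibres of $S_{d,k}$ over $T_r$ are coordinate simplices. Summing their volumes gives
$$G(S_{d,k})\ge\frac{\kappa t_d^2\,\|h\|^n}{n!\,t_{r+1}^{n+1}}.$$
This proves (15).

### Step 5. We have $a_j\le1$ for all $j<d$

Let $j$ be the first index with $a_j>1$, or $j=d$ if there is none. Then $j>r$.

For $i<j$ put $\varepsilon_i=1/\Lambda_i$ and $\beta_i=\varepsilon_{i-1}-\varepsilon_i$. Then $\varepsilon_i=b_i\beta_i\le\beta_i$, so the $\beta_i$ decrease and all these indices are steep. Also $V_i=1/(\beta_1\cdots\beta_i)$. The bound $b_i\ge1/V_{i-1}$ from Lemma 8 is exactly (PS). Lemma 4 and the identity $V_i=\ell_iV_{i-1}\Lambda_{i-1}$ give
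$$\Lambda_i\le t_{i+1},\quad V_i\Lambda_i\le t_{i+1}^2\quad(i<j);\qquad V_i\le\theta t_{i+1}\quad(i\le j,\ i<d).\tag{16}$$

Suppose that $j<d$. Put $\hat\ell_i=\theta$ for $i<d$ and $\hat\ell_d=\kappa$. We prove by induction on $i$ that
$$W_i\le0.9\,\hat\ell_i\,t_i^2\qquad(j<i\le d).\tag{17}$$
The case $i=d$ contradicts (15).

Fix $i$ and put $n=i-j$. By Lemma 8, (16) and the induction hypothesis,
$$\lambda_l\le\theta\operatorname{Vol}P_{l-1}\le\theta^2t_l\qquad(j<l<i).$$
Put $B=\lambda_{j+1}^{n-1}A_{j+1}^i$, with $B=1$ if $n=1$, and put $K=\hat\ell_{j+1}B$. By (13),
$$A_j^i\le K\le(1+o(1))\,\hat\ell_i\prod_{l=j+1}^it_l^{i-l}.$$

For $s\in[-a_j,b_j]$ define three functions:

- $F(s)$ is the normalized volume of the fibre of $P_i$ over $se_j\in P_j$.
- $w(s)$ is the length of the fibre of $P_{j+1}$ over $se_j$.
- $M(s)$ is the largest normalized volume of a fibre of $P_i$ over a point of that segment.

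Then $F\le nwM$. The functions $F^{1/n}$, $w$ and $M^{1/(n-1)}$ are concave, except that for $n=1$ we simply have $M=1$. Moreover, $F(0)\le K$ and $M(0)\le B$. Since $-e_j$ is an interior lattice point of $P_j$, we also have $w(-1)\le\hat\ell_{j+1}$.

Put $q=\theta t_j$. By Lemma 8 and (16), both $0$ and $-1$ have distance at least $1/q$ from the ends of $[-a_j,b_j]$. So a nonnegative concave function $f$ satisfies $f(s)\le f(s_0)(1+q|s-s_0|)$ for $s_0\in\{0,-1\}$. In particular,
$$F(s)\le K(1+q|s|)^n.\tag{18}$$
As $a_j\le\theta$ and $b_j\le\theta-1$, the right side has integral at most $(1+o(1))Kq^n/(n+1)$.

On $[-1,-1+\frac1{4n}]$ the right side of (18) is at least $\frac34Kq^n$. On the same interval, $F\le nwM$ gives
$$F(s)\le nK\Big(1+\frac q{4n}\Big)(1+q)^{n-1}=\big(\tfrac14+o(1)\big)Kq^n.$$
Subtracting this saving, we get $A_{j-1}^i=(n+1)\int F\le(\frac78+o(1))Kq^n$. By (14) and (16),
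$$W_i\le\big(\tfrac78+o(1)\big)\,\hat\ell_i\;t_j^{n+2}\prod_{l=j}^it_l^{i-l}.$$
Finally, (1) gives
$$t_j^{n+2}\prod_{l=j}^it_l^{i-l}=t_j^2\prod_{m=j+1}^i(t_j\cdot t_j\cdots t_{m-1})\le t_j^2t_{j+1}\cdots t_i\le t_i^2.$$
This proves (17) and gives the contradiction. Hence $j=d$, and (16) holds for all $i<d$.

### Step 6. An enclosing region

Let $x_1,\dots,x_d$ be lattice coordinates adapted to the flag, with $y_i=1+x_i$ for $i\le r$. Below, "earlier terms" means a real linear form in the coordinates of smaller index.

The fibre of $P$ over $0\in P_{d-1}$ lies in $[-a,\kappa-a]$ for some integer $a$. Supporting hyperplanes at its ends give two functions that are nonnegative on $P$:
$$y_d=a+x_d+\text{earlier terms},\qquad y'=\kappa-a-x_d+\text{earlier terms}.$$
Put $g_{d-1}=(y_d+y')/\kappa$. This is a nonnegative affine function on $P_{d-1}$ with $g_{d-1}(0)=1$.

For $j=d-1,\dots,r+1$ proceed as follows. Choose the sign of $x_j$ so that its coefficient in $g_j$ is $-\gamma_j\le0$. By Step 5, the fibre of $P_j$ over $0$ lies in $[-1,1]$. So there is a function
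$$y_j=1+x_j+\text{earlier terms}$$
that is nonnegative on $P_j$. Then $g_{j-1}=g_j+\gamma_jy_j$ does not depend on $x_j$ and is nonnegative on $P_{j-1}$. Since $\pm b_je_j\in P_j$,
$$\mu_j:=\frac{g_{j-1}(0)}{g_j(0)}\le1+\frac1{b_j}=\lambda_j\le\theta^2s_j.$$

Put $\mu_j=s_j$ for $j\le r$, and now define
$$\varepsilon_j=\frac1{\mu_1\cdots\mu_j},\qquad\alpha_j=\varepsilon_{j-1}-\varepsilon_j,\qquad\varepsilon=\varepsilon_{d-1}.$$
By (16), $\varepsilon_j\ge1/\Lambda_j\ge1/t_{j+1}$.

Over $0\in P_r$, the fibres of $P\to P_{d-1}$ have length at most $\kappa g_{d-1}\le\kappa g_r(0)=\kappa/(\varepsilon t_{r+1})$. Therefore
$$W_d\le d\kappa W_{d-1}/\varepsilon\le d\kappa\theta t_d/\varepsilon.$$
With (15) this gives $\varepsilon\le2d/t_d$, that is, $\prod_{r<j<d}(\mu_j/s_j)\ge1/(2d)$. Each factor is at most $\theta^2$, so $\mu_j\ge s_j/(3d)>2$ for $j>r$. Consequently $\alpha=(\alpha_1,\dots,\alpha_{d-1})$ is decreasing, and all its indices are steep.

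Let $z=g_r/g_r(0)$, a convex combination of $y_1,\dots,y_r,h$. Since $\gamma_j=\alpha_j/\varepsilon$, the inequality $y'\ge0$ shows that $P$ is contained in
$$\Sigma=\Big\{y\ge0:\ (y_1,\dots,y_r)\in T_r,\ \ \sum_{r<j<d}\alpha_jy_j+\frac\varepsilon\kappa y_d\le\frac{z(y_1,\dots,y_r)}{t_{r+1}}\Big\}.$$
If $z=h$ and $\alpha=\sigma$, then $\Sigma=S_{d,k}$ in the coordinates $y$.

The change from $x$ to $y$ is unitriangular. It turns $\mathbb Z^d$ into an affine lattice $\Gamma$ of determinant $1$. This $\Gamma$ contains $(1,\dots,1,a)$ and is invariant under translation by $e_d$.

### Step 7. Conclusion

**The case $G(P)\ge G(S_{d,k})$.** Rounding down is injective on $\Gamma$, because the first nonzero coordinate of a difference of two of its points is an integer. It maps $P\cap\Gamma$ into $\Sigma\cap\mathbb Z^d$. Hence
$$G(P)\le\sum_{p\in T_r\cap\mathbb Z^r}\Phi(z(p)),\qquad\Phi(u)=\sum_{m_{r+1},\dots,m_{d-1}\ge0}\Big(1+\frac\kappa\varepsilon\Big(\frac u{t_{r+1}}-\sum_{r<j<d}\alpha_jm_j\Big)\Big)_+.$$
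The function $\Phi$ is convex and strictly increasing on $[0,\infty)$.

For each integer $m\ge1$, the map $p\mapsto p-me_i$ injects the lattice points of $T_r$ with $y_i\ge m$ into those with $h\ge m$. For $m=t_{r+1}$, only the second set is nonempty. Thus $\sum_p\Phi(y_i(p))<\sum_p\Phi(h(p))$. By convexity,
$$G(P)\le\sum_p\Phi(h(p))\le\Psi_\kappa(\alpha),$$
and $G(P)=\Psi_\kappa(\alpha)$ requires $z=h$.

By Lemma 6(a), $\Psi_\kappa(\alpha)\le\Psi_\kappa(\alpha')$, where
$$\alpha'=(1/s_1,\dots,1/s_{d-2},\,1/t_{d-1}-\varepsilon).$$
Since $1/t_d\le\varepsilon\le2d/t_d$, this point lies on the segment from $\sigma$ to $\alpha''=(1/s_1,\dots,1/s_{d-2},1/(2t_{d-1}))$. Summing over the lattice points $p$ of $T_{d-2}$, with $v=h_{d-2}(p)$, we have
$$\Psi_\kappa(\alpha'')=\sum_p(2v+1)(1+\kappa v)<\sum_p(v+1)(1+4\kappa v)\le\sum_p\sum_{l=0}^v\big(1+\kappa(v+lt_{d-1})\big)\le\Psi_\kappa(\sigma).$$
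Lemma 6(b) gives $G(P)\le\Psi_\kappa(\sigma)=G(S_{d,k})$. So equality holds throughout, which forces $z=h$ and $\varepsilon=1/t_d$.

Now $\prod_{j<d}\mu_j=t_d\ge\Lambda_{d-1}$ and $\mu_j\le\lambda_j$, so $\mu_j=\lambda_j$ for all $j$. Thus $\alpha$ is the sequence $\beta$ of Step 5 and satisfies (PS). This gives $Y_{d-1}\le0$, and Lemma 4(b) yields $\alpha=\sigma$.

Therefore $\Sigma=S_{d,k}$, and rounding maps $P\cap\Gamma$ onto $S_{d,k}\cap\mathbb Z^d$. As in Section 3, the integer points on the facet opposite $0$ must belong to $\Gamma$. They include $\kappa t_de_d$ and $e_i+\kappa t_d(1-1/s_i)e_d$ for $i<d$. Hence $\Gamma$ contains $0,e_1,\dots,e_d$, and so $\Gamma=\mathbb Z^d$. Rounding is then the identity, and $P=S_{d,k}$.

**The case $\operatorname{Vol}P\ge\kappa t_d^2$.** For fixed $\alpha$, the volume of $\Sigma$ is proportional to $\int_{T_r}z^{d-r}$. This is convex in $z$, and
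$$\int_{T_r}y_i^{d-r}=(s_i/t_{r+1})^{d-r}\int_{T_r}h^{d-r}.$$
So it is largest exactly when $z=h$. With Lemma 4(b),
$$\operatorname{Vol}P\le\operatorname{Vol}\Sigma\le\frac\kappa{\alpha_1\cdots\alpha_{d-1}\varepsilon}\le\kappa t_d^2.$$
Equality must hold throughout. Hence $z=h$, $\alpha=\sigma$ and $P=\Sigma=S_{d,k}$ in the coordinates $y$.

The vertices of $P$ lie in $\Gamma$. So $\Gamma$ is a lattice containing $s_ie_i$ for $i<d$, as well as $e_d$ and $(1,\dots,1,a)$. By the Chinese remainder theorem it contains every $e_i$. Thus $\Gamma=\mathbb Z^d$.

In both cases $P\cong S_{d,k}$, which proves Theorem 2. ∎

## References

[A1] G. Averkov, *On the size of lattice simplices with a single interior lattice point*, arXiv:1103.0629.

[A2] G. Averkov, *Local optimality of Zaks–Perles–Wills simplices*, arXiv:1803.04852.

[AKN1] G. Averkov, J. Krümpelmann, B. Nill, *Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results*, arXiv:1309.7967. (The conjecture in that title concerns the coefficient of asymmetry.)

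[AKN2] G. Averkov, J. Krümpelmann, B. Nill, *Lattice simplices with a fixed positive number of interior lattice points: a nearly optimal volume bound*, arXiv:1710.08646.

[B] G. Balletti, *Enumeration of lattice polytopes by their volume*, Discrete Comput. Geom. 65 (2021).

[BK] G. Balletti, A. Kasprzyk, *Three-dimensional lattice polytopes with two interior lattice points*, arXiv:1612.08918.

[BKN] G. Balletti, A. Kasprzyk, B. Nill, *On the maximum dual volume of a canonical Fano polytope*, arXiv:1611.02455.

[CCJP] J. B. Caicedo, F. Castillo, M. Juhnke, G. Poullot, *Sylvester simplices: triangulations and Ehrhart-theoretic aspects*, arXiv:2609.23710.

[H] D. Hensley, *Lattice vertex polytopes with interior lattice points*, Pacific J. Math. 105 (1983).

[K] A. Kasprzyk, *Canonical toric Fano threefolds*, Canad. J. Math. 62 (2010).

[LTTZ] F. Liu, J. Tang, S. Tao, Z. Zhang, *The Zaks–Perles–Wills volume conjecture I: three-dimensional lattice polytopes*, arXiv:2611.22337.

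[LZ] J. Lagarias, G. Ziegler, *Bounds for lattice polytopes containing a fixed number of interior points in a sublattice*, Canad. J. Math. 43 (1991).

[N] B. Nill, *Volume and lattice points of reflexive simplices*, arXiv:math/0412480.

[P] O. Pikhurko, *Lattice points in lattice polytopes*, Mathematika 48 (2001).

[S] P. R. Scott, *On convex lattice polygons*, Bull. Austral. Math. Soc. 15 (1976).

[ZPW] J. Zaks, M. Perles, J. Wills, *On lattice polytopes having interior lattice points*, Elem. Math. 37 (1982).
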